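# The Fargues–Scholze correspondence has finite fibers for every $p$-adic reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a finite extension of $\mathbb Q_p$. We prove that the depth of an irreducible representation of $G$ exceeds the depth of its Fargues–Scholze parameter by at most a constant. It follows that every Fargues–Scholze packet is finite. There is no hypothesis on $G$ or $p$, and no construction of supercuspidal representations is used. The proof degenerates $G$ to a Heisenberg-type group, and a Hecke operator to a Gauss sum on a Banach–Colmez space.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with residue field $\mathbb F_q$ and ramification index $e$. Let $G$ be a connected reductive group over $F$. Fix a prime $\ell\neq p$, a field $k\in\{\overline{\mathbb Q}_\ell,\overline{\mathbb F}_\ell\}$, and $\sqrt q\in k$. Write ${}^LG=\widehat G\rtimes Q$, where $Q$ is the finite quotient of $W_F$ acting faithfully on $\widehat G$.

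Fargues and Scholze [FS] attach a semisimple parameter $\varphi_\pi\colon W_F\to{}^LG(k)$ to each irreducible smooth $k$-representation $\pi$ of $G(F)$. Let $d(\pi)$ be the Moy–Prasad depth of $\pi$. Using the upper numbering filtration of inertia, put
$$d(\varphi)=\inf\{r>0:\varphi(I_F^r)=1\}<\infty .$$

**Theorem A.** There is a constant $c=c(G,F,\ell)$ such that
$$d(\pi)\le d(\varphi_\pi)+c$$
for every irreducible smooth $k$-representation $\pi$ of $G(F)$.

**Theorem B.** For every semisimple parameter $\varphi$, only finitely many irreducible smooth $k$-representations $\pi$ of $G(F)$ have $\varphi_\pi$ conjugate to $\varphi$.

**Corollary C.** Let $k=\overline{\mathbb Q}_\ell$. Only finitely many Bernstein components of $G(F)$ lie over a given connected component of the stack of $L$-parameters. If $G$ is quasi-split, the summand of the Whittaker sheaf on $\mathrm{Bun}_G$ belonging to that component is compact.

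The last assertion is predicted by the categorical local Langlands conjecture of [FS].

The constant in Theorem A cannot be omitted: the simple supercuspidal representations of $\mathrm{SL}_2(\mathbb Q_2)$ have depth $1/2$, while their parameters have depth $1/3$ (see [GR]). Our constant is ineffective. We do not prove a reverse inequality, and we do not treat fields of positive characteristic.

### Previous results

Finiteness of the fibers is a basic expected property of the correspondence. It is listed as open in general in [CF1]. It was known in two situations.

1. It holds when $\varphi_\pi$ has been compared with a classical correspondence. This covers tori and $\mathrm{GL}_n$ [FS], inner forms of $\mathrm{GL}_n$ [HKW], and $\mathrm{GSp}_4$, unitary and special orthogonal groups, and various related groups [Ham, BMHN, Pe, DvHKZ].
2. Cotner and Feng [CF2] prove finiteness and exact depth preservation, in any characteristic, when $G$ is tamely ramified and $p$ does not divide the order of the Weyl group. Their proof rests on Yu's construction of cuspidal representations.

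Theorems A and B cover all $p$-adic groups. In particular they cover exceptional groups at bad primes and wildly ramified groups, whose cuspidal representations are not classified. Finiteness is also one of the inputs needed in the Hansen–Mann approach to the categorical conjecture; see [CF2, §1.2].

### Method

Hansen–Kaletha–Weinstein [HKW] and Gulotta [Gu] compute characters of the cohomology of local shtuka spaces by localizing at modifications that come from tori. Their formulas do not see the Weil group action. We localize at such modifications in a different way, which does see it.

Suppose $\pi_n$ is a sequence of cuspidal representations whose depths tend to infinity.

- After rescaling, $G$ contracts to a two-step nilpotent group, and $\pi_n$ converges to a Heisenberg representation (§3).
- A Schubert cell, with its $G(F)$-torsor, contracts along with $G$ (§4).
- In the limit, the cup product on compactly supported cohomology is nonzero. This is the geometric form of the computation of the absolute value of a Gauss sum (§5).
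- A class with nonzero cup product spreads out to all large $n$, over a field independent of $n$. It survives in a Hecke operator applied to $\pi_n$. Lubin–Tate theory then produces a deep element of inertia that acts on it nontrivially (§6).

Several ideas come from elsewhere. The choice of cocharacter in §4 imitates the proof in [AGKRRV] that Hecke-lisse sheaves have nilpotent singular support. Detecting classes through the map $H_c^*\to H^*$ of an open subset is the method of special affinoids [BW, Mi, Ta]. Section 5 is inspired by the Fourier transform of [AL].

## 2. Reductions

Put $\Lambda=\overline{\mathbb F}_\ell$. All sheaves have coefficients in $\Lambda$. We use the six functors of [Sch]. In particular, $Rf_!$ commutes with base change and colimits and satisfies the projection formula.

### 2.1. Hecke operators

We use the following from [FS, §§IX.2, IX.4].

For each finite set $I$ and each $V\in\mathrm{Rep}_\Lambda(({}^LG)^I)$ there is a functor
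$$T_V\colon D(\mathrm{Bun}_G)\to D(\mathrm{Bun}_G\times[*/W_F^I]).$$
These functors are linear and monoidal in $V$, and compatible with fusion. When $|I|=1$, the pullback of $T_V\mathcal A$ to $\mathrm{Bun}_G\times\mathrm{Div}^1$ is $Rh_{2*}(h_1^*\mathcal A\otimes\mathcal S_V)$. Here $h_1,h_2$ are the projections from the Hecke stack and $\mathcal S_V$ is the Satake sheaf.

Let $i\colon[*/G(F)]\to\mathrm{Bun}_G$ be the open substack of trivial bundles. Excursion operators act on $i_!\pi$ by their values at $\varphi_\pi$.

The next lemma is an Eichler–Shimura relation; compare [La, Ko]. We give a proof that works for every $\ell$.

**Lemma 2.1.** Let $\pi$ be irreducible over $\Lambda$, let $V\in\mathrm{Rep}_\Lambda({}^LG)$, and let $w\in W_F$. The endomorphism $w$ of $T_V(i_!\pi)$ is killed by the characteristic polynomial of $\varphi_\pi(w)$ on $V$.

*Proof.* Consider a representation $W$ of $({}^LG)^2$ with maps $\alpha\colon V\to W$ and $\beta\colon W\to V$ that are equivariant for the diagonal. This triple defines a function and an operator,
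$$\Phi(g)=\beta\circ(g,1)\circ\alpha\in\mathrm{End}(V),\qquad [\Phi]=T_\beta\circ(w,1)\circ T_\alpha\in\mathrm{End}(T_Vi_!\pi).$$
We have $\beta\circ(g,h)\circ\alpha=\Phi(gh^{-1})h$. So if $\Phi=0$, then $\beta$ kills the subrepresentation generated by $\alpha(V)$, and the operator vanishes. Taking direct sums of triples, we see that $[\Phi]$ depends only on $\Phi$, and does so linearly.

For a representation $U$, the function $\mathrm{tr}(g|U)\,\mathrm{id}_V$ comes from $W=U\boxtimes(U^*\otimes V)$. Its operator is $T_V$ applied to an excursion operator, so it is the scalar $\mathrm{tr}(\varphi_\pi(w)|U)$.

If $\Phi$ comes from $(W,\alpha,\beta)$, then $g\Phi(g)$ comes from $W\otimes(V\boxtimes V^*)$, with the maps $\alpha\otimes\mathrm{coev}$ and $y\otimes v\otimes f\mapsto f(\beta y)v$. Separate the four legs and write $(w,1,w,1)=(1,1,w,1)(w,1,1,1)$. The triangle identity for $V$ then gives $[g\Phi]=w\circ[\Phi]$.

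Now apply $[\,\cdot\,]$ to the Cayley–Hamilton identity $\sum_j(-1)^j\,\mathrm{tr}(g|\wedge^jV)\,g^{\dim V-j}=0$. ∎

### 2.2. Reduction to cuspidal representations modulo $\ell$

Fix a nondegenerate invariant symmetric form $(\ ,\ )$ on $\mathfrak g=\mathrm{Lie}\,G$. Fix a smooth character $\psi\colon F\to\Lambda^\times$ such that $\mathcal O_F$ is the largest fractional ideal in its kernel.

Choose an $\mathcal O_F$-lattice $L\subset\mathfrak g$ such that the sets $K_m=\exp(p^mL)$, for $m\ge0$, are pro-$p$ groups normal in $K_0$, and $\log$ induces isomorphisms $K_m/K_{2m}\cong p^mL/p^{2m}L$. Any lattice multiplied by a large power of $p$ will do. Let $L^*$ be the dual lattice, and put
$$m(\pi)=\min\{m\ge0:\pi^{K_{2m}}\ne0\}.$$
For a fixed point $x$ of the building there is a constant $c_0$ with $G(F)_{x,em+c_0}\subset K_m$ for all $m$. Hence $d(\pi)\le 2e\,m(\pi)+c_0$.

A representation is *cuspidal* if all its proper Jacquet modules vanish.

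**Theorem 2.2.** The function $2e\,m(\pi)-d(\varphi_\pi)$ is bounded above on irreducible cuspidal $\Lambda$-representations of $G(F)$.

*Proof of Theorem A, assuming Theorem 2.2.* An irreducible $\pi$ embeds in the parabolic induction of an irreducible cuspidal representation $\sigma$ of a Levi subgroup. Then $d(\pi)=d(\sigma)$ by [MP] and [Vi, II.5], and $d(\varphi_\pi)=d(\varphi_\sigma)$ by [FS, Theorem I.9.6]. There are finitely many conjugacy classes of Levi subgroups. This proves Theorem A over $\Lambda$, and reduces the case $k=\overline{\mathbb Q}_\ell$ to cuspidal $\pi$.

An unramified twist changes neither depth. After such a twist, a cuspidal $\pi$ has a stable lattice [Vi, II.4.12]. Let $\bar\pi$ be an irreducible subquotient of its reduction. Taking invariants under pro-$p$ groups is exact, so $d(\pi)\le d(\bar\pi)$.

Excursion operators are defined integrally. So if $w$ lies in wild inertia and $\varphi_\pi(w)=1$, then $\varphi_{\bar\pi}(w)$ is unipotent. It also has $p$-power order, so it is trivial. Therefore
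$$d(\pi)\le d(\bar\pi)\le d(\varphi_{\bar\pi})+c\le d(\varphi_\pi)+c.\qquad∎$$

*Proof of Theorem B and Corollary C.* By Theorem A, for each $r$ there is an open pro-$p$ subgroup $K$ such that $\pi^K\ne0$ whenever $d(\varphi_\pi)\le r$.

Dat, Helm, Kurinczuk and Moss prove that the Hecke algebra $\mathbb Z_\ell[\sqrt q][K\backslash G(F)/K]$ is a finitely generated module over the excursion algebra [DHKM, proof of Theorem 1.2]. Its specialization at $\varphi$ is therefore a finite-dimensional $k$-algebra. The spaces $\pi^K$ with $\varphi_\pi\sim\varphi$ are pairwise non-isomorphic simple modules over this algebra. This proves Theorem B.

On a connected component of the stack of parameters, the restriction to wild inertia is constant up to conjugacy. Only finitely many Bernstein components have $K$-fixed vectors. This gives the first claim of Corollary C. The second follows because each Bernstein summand of the Gelfand–Graev representation is finitely generated [BH], hence compact, and $i_!$ preserves compact objects. ∎

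For the rest of the paper, suppose that Theorem 2.2 is false. Choose irreducible cuspidal $\Lambda$-representations $\pi_n$ such that, with $m_n=m(\pi_n)$,
$$2e\,m_n-d(\varphi_{\pi_n})\longrightarrow\infty.\tag{2.1}$$
We pass to subsequences freely, and assume that $m_n$ is strictly increasing. Put
$$\epsilon_n=p^{m_n},\qquad \Sigma=\{\epsilon_n\}_n\cup\{0\}\subset F .$$
The set $\Sigma$ is profinite.

## 3. The limit of the representations

### 3.1. The limiting direction

Since $K_{m_n}/K_{2m_n}$ is an abelian $p$-group, there are $0\ne v_n\in\pi_n$ and $X_n\in L^*$ with
$$\exp(x)\,v_n=\psi\big(\epsilon_n^{-2}(X_n,x)\big)\,v_n\qquad(x\in\epsilon_nL).\tag{3.1}$$
Choose $v_n'\in\pi_n^\vee$ transforming by the inverse character, with $\langle v_n,v_n'\rangle=1$. We may assume that $X_n$ converges to some $X\in L^*$.

**Lemma 3.1.** The semisimple part $X_s$ of $X$ is nonzero.

*Proof.* Suppose $X$ is nilpotent. By Jacobson–Morozov there is $g\in G(F)$ with $\mathrm{Ad}(g)X\in p^2L^*$. For large $n$ we have $\mathrm{Ad}(g)X_n\in p^2L^*$ and $\mathrm{Ad}(g^{-1})\,p^{2m_n-2}L\subset p^{m_n}L$. By (3.1), $K_{2m_n-2}$ fixes $gv_n$. This contradicts the definition of $m_n$. ∎

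Let $M=Z_G(X_s)$ and $S=Z(M)^\circ$, with Lie algebras $\mathfrak m$ and $\mathfrak s$. Then $M=Z_G(S)$ and
$$\mathfrak g=\mathfrak v\oplus\mathfrak m,\qquad\mathfrak v=\mathfrak m^\perp .$$
The operator $\mathrm{ad}\,X$ is invertible on $\mathfrak v$. Hence
$$\omega(a,a')=(X,[a,a'])$$
is an $S$-invariant symplectic form on $\mathfrak v$. The case $\mathfrak v=0$ is allowed.

The decomposition $\mathfrak m=\mathfrak s\oplus[\mathfrak m,\mathfrak m]$ is orthogonal, and the $\mathfrak s$-component of $X$ is $X_s$. So $(X,\cdot)$ is nonzero on $\mathfrak s$.

The conjugation map $G\times\mathfrak m\to\mathfrak g$ is submersive at $(1,X)$. After translating $v_n$, $v_n'$ and $X_n$ by elements of $K_0$ that tend to $1$, we may therefore assume
$$X_n\in\mathfrak m\quad\text{for all }n.\tag{3.2}$$

### 3.2. Contracting the group

Start with $G\times\mathrm{Spec}\,F[\epsilon]$ and dilate along the identity of the fiber $\epsilon=0$. The new special fiber is the vector group $\mathfrak g$. Dilate again along its subgroup $\mathfrak v$. The result is a smooth affine group scheme $\mathcal G$ over $F[\epsilon]$, equal to $G$ away from $\epsilon=0$ (see [MRR] for dilatations). Let $H$ be its fiber at $0$.

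Explicitly, $\mathcal O(\mathcal G)$ is generated over $\mathcal O(G)[\epsilon]$ by the functions $f/\epsilon$ with $f(1)=0$, together with the functions $f/\epsilon^2$ with $f(1)=0$ and $df_1|_{\mathfrak v}=0$.

Write $\mathcal G(F)$ for the $F$-analytic manifold of $F$-points of the total space. It is a family of groups over $F$.

**Lemma 3.2.** The map $(\epsilon,a,c)\mapsto(\epsilon,\exp(\epsilon a+\epsilon^2c))$ extends to an analytic isomorphism from a neighborhood of $\{0\}\times\mathfrak v\times\mathfrak m$ onto a neighborhood of $H(F)$ in $\mathcal G(F)$. It identifies $H$ with $\mathfrak v\times\mathfrak m$, with group law
$$(a,c)(a',c')=\big(a+a',\ c+c'+\tfrac12[a,a']_{\mathfrak m}\big).$$

*Proof.* Choose functions $x_i,z_j$ on $G$ vanishing at $1$, whose differentials at $1$ are bases of $\mathfrak v^*$ and $\mathfrak m^*$ respectively. Then $\epsilon,\ x_i/\epsilon,\ z_j/\epsilon^2$ are étale coordinates on $\mathcal G$ along $H$, and they identify $H$ with an affine space.

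In these coordinates our map is analytic. At $\epsilon=0$ it has the form $(a,c)\mapsto(a,\ c+\text{quadratic in }a)$, which is an isomorphism of varieties. This gives the first claim. The group law follows from the Campbell–Hausdorff formula. ∎

Put $\psi_X(c)=\psi((X,c))$. This is a character of the central subgroup $\mathfrak m\subset H(F)$. The quotient of $H(F)$ by the kernel of $(X,\cdot)|_{\mathfrak m}$ is the Heisenberg group of $(\mathfrak v,\omega)$.

By the Stone–von Neumann theorem, every smooth representation of $H(F)$ on which $\mathfrak m$ acts by $\psi_X$ is a direct sum of copies of one irreducible admissible representation $\eta$. The proof in [MVW, Ch. 2] applies over $\Lambda$, because all compact subgroups involved are pro-$p$.

Let $\mathcal G_\Sigma\subset\mathcal G(F)$ be the preimage of $\Sigma$.

**Proposition 3.3.** After passing to a subsequence, there are sheaves $\Pi,\Pi'$ on $\Sigma$ with continuous actions of $\mathcal G_\Sigma$, and an invariant pairing $\Pi\otimes\Pi'\to\Lambda$, such that:

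- the stalks at $\epsilon_n$ are $\pi_n$ and $\pi_n^\vee$;
- the stalks at $0$ are $\eta$ and $\eta^\vee$, with their canonical pairing.

*Proof.* Call a sequence $u_n\in\pi_n$ *smooth* if there is an open neighborhood $\Omega\subset\mathcal G_\Sigma$ of $1\in H(F)$ whose fiber over $\epsilon_n$ fixes $u_n$ for all large $n$. Let $P\subset\prod\pi_n/\bigoplus\pi_n$ be the space of classes of smooth sequences.

For $h\in H(F)$ choose $h_n\to h$ in $\mathcal G_\Sigma$, and put $h\cdot(u_n)=(h_nu_n)$. This is independent of the choice and makes $P$ a smooth representation of $H(F)$. Define $P'$ in the same way from the $\pi_n^\vee$. There is an invariant pairing
$$P\otimes P'\to\textstyle\prod\Lambda/\bigoplus\Lambda .$$

By (3.1) and (3.2),
$$\exp(\epsilon_na+\epsilon_n^2c)\,v_n=\psi((X_n,c))\,v_n\qquad(a\in L\cap\mathfrak v,\ \ \epsilon_nc\in L\cap\mathfrak m).$$
So $v=(v_n)$ is smooth, and $\mathfrak m$ acts on it by $\psi_X$. Thus $v$ generates a sum of copies of $\eta$. Likewise $v'=(v_n')$ generates a sum of copies of $\eta^\vee$.

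Since $\langle v,v'\rangle=1$, some copy of $\eta$ pairs nontrivially with some copy of $\eta^\vee$. By Schur's lemma, the pairing on these copies is the canonical pairing times a nonzero element $(\kappa_n)\in\prod\Lambda/\bigoplus\Lambda$. Pass to the subsequence where $\kappa_n\ne0$, and divide the $n$-th pairing by $\kappa_n$.

Define $\Pi$ to have the stated stalks. A section near $0$ is a vector of the chosen copy of $\eta$ together with a sequence representing it. Define $\Pi'$ similarly. The actions are continuous because the sequences are smooth. ∎

### 3.3. Ellipticity

The next lemma is the only place where cuspidality is used. It is a version of the standard argument that split types do not occur in cuspidal representations.

**Lemma 3.4.** The torus $S/Z(G)^\circ$ is anisotropic.

*Proof.* Otherwise $S$ has an $F$-rational cocharacter $\nu$ that is not central in $G$. Decompose $\mathfrak v=\mathfrak u_-\oplus\mathfrak u_0\oplus\mathfrak u_+$ according to the sign of the weights of $\nu$. Then $\mathfrak u_+$ is the Lie algebra of the unipotent radical $U$ of a proper parabolic subgroup. Put $z=\nu(p)$.

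Choose graded lattices $A_\pm\subset\mathfrak u_\pm$ that are dual under $\omega$, and a lattice $A_0\subset\mathfrak u_0$ with $\omega(A_0,A_0)\subset2\mathcal O_F$. Choose a lattice $D\subset\mathfrak m$ containing $\frac12[a,a']_{\mathfrak m}$ for all $a,a'\in A_-+A_0+\mathrm{Ad}(z^{-1})A_+$. In $H(F)$ put
$$J_\pm=A_\pm\times0,\qquad J_0=A_0\times D,\qquad J=J_-J_0J_+ .$$
Then $J$ is a compact open subgroup, and $\chi(j_-(a,c)j_+)=\psi_X(c)$ is a character of $J$.

Transport these sets and $\chi$ to the fiber over $\epsilon_n$ by the chart of Lemma 3.2. By compactness, for large $n$ we get pro-$p$ groups $J_n,J_{n,\pm},J_{n,0}$ and a character $\chi_n$ of $J_n$. Multiplication $J_{n,-}\times J_{n,0}\times J_{n,+}\to J_n$ is bijective for large $n$. Indeed, in the chart it belongs to an analytic family of maps of compact manifolds which is an isomorphism at $\epsilon=0$.

So the idempotent of $(J_n,\chi_n)$ factors as
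$$\mathsf e=\mathsf e_-\mathsf e_0\mathsf e_+=\mathsf e_+\mathsf e_0\mathsf e_- .$$
The representation $\eta$ has a nonzero $(J,\chi)$-eigenvector, since the representation compactly induced from the character $\chi\psi_X$ of $J\mathfrak m$ is a sum of copies of $\eta$. By Proposition 3.3 and compactness of $J$, it follows that $\mathsf e\pi_n\ne0$ for large $n$.

We have $zJ_{n,+}z^{-1}\subset J_{n,+}$ and $z^{-1}J_{n,-}z\subset J_{n,-}$, and $z$ centralizes $J_{n,0}$. Hence
$$(\mathsf ez\mathsf e)^j=\mathsf ez^j\mathsf e\quad(j\ge1),\qquad \mathsf ez^{-1}\mathsf ez\mathsf e=\mathsf e\,(z^{-1}\mathsf e_+z)\,\mathsf e .$$

Let $u=\exp(\epsilon_na)$, with $a$ in the compact set $\mathrm{Ad}(z^{-1})A_+\smallsetminus A_+$. Choose $a'\in A_-$ with $\psi(\omega(a,a'))\ne1$, and put $u'=\exp(\epsilon_na')$. For large $n$, uniformly in $a$ and $a'$, we have $uu'u^{-1}\in J_n$ and
$$\chi_n(uu'u^{-1})=\psi(\omega(a,a'))\ne1=\chi_n(u').$$
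So $\mathsf eu\mathsf e=0$. Consequently $\mathsf ez^{-1}\mathsf ez\mathsf e$ equals $\mathsf e$ times a power of $p$. It follows that $\mathsf ez^j\mathsf e$ is injective on $\mathsf e\pi_n$ for every $j\ge1$.

On the other hand, $\mathsf ez^j=\mathsf e_-\mathsf e_0z^j(z^{-j}\mathsf e_+z^j)$, and the groups $z^{-j}J_{n,+}z^j$ exhaust $U(F)$. Since $\pi_n$ is cuspidal, $\mathsf ez^j$ kills any given vector once $j$ is large. This is a contradiction. ∎

## 4. Contracting a Schubert cell

Let $E/F$ be a finite Galois extension that splits $S$ and $G$. Choose $\lambda\in X_*(S)$ such that
$$(X,d\lambda(1))\ne0,\qquad\langle\alpha,\lambda\rangle\ne0\ \text{ for every weight $\alpha$ of $S$ on $\mathfrak v$}.$$
These conditions exclude only finitely many proper subspaces.

Let $\mathfrak v(j)\subset\mathfrak v_E$ be the weight $j$ subspace for $\lambda$. Let $\mathfrak v^+$ and $\mathfrak v^-$ be the sums of the positive and the negative weight spaces. They are complementary Lagrangians, and $\mathfrak v^-$ is the Lie algebra of the unipotent radical $N$ of a parabolic subgroup of $G_E$.

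Let $C$ be the completed algebraic closure of $F$, and let $\breve E$ be the completed maximal unramified extension of $E$. We work over
$$\Delta=\underline\Sigma\times\mathrm{Spd}\,\breve E .$$

An affinoid perfectoid space over $\Delta$ has an untilt, which is a divisor on its Fargues–Fontaine curve. Let $B^+$ be the completed local ring along this divisor, let $\xi$ be a local generator of its ideal, and put $B=B^+[1/\xi]$. Let $B_e$ be the ring of functions on the curve with poles only along the divisor. These rings are $F[\epsilon]$-algebras through $\Sigma\subset F$, and $B^+$ is an $E$-algebra. We have the fundamental exact sequence of v-sheaves
$$0\to\underline F\to B_e\to B/B^+\to0.\tag{4.1}$$

### 4.1. The space

Let $\mathcal N$ be the group scheme over $E[\epsilon]$ with underlying space $\mathfrak v^-$ and polynomial group law $\epsilon^{-1}\log(\exp(\epsilon y)\exp(\epsilon y'))$. By the description of $\mathcal O(\mathcal G)$, the map $y\mapsto\exp(\epsilon y)$ extends to a homomorphism $\iota\colon\mathcal N\to\mathcal G_E$. At $\epsilon=0$ it is $y\mapsto(y,0)$. Define v-sheaves
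$$\mathcal N^\lambda=\bigoplus_{j>0}\mathfrak v(-j)\otimes_E\xi^{-j}B^+\subset\mathcal N(B),\qquad\mathcal Y=\mathcal N^\lambda/\mathcal N(B^+).$$
Let $f\colon\mathcal Y\to\Delta$ be the projection, and put $d=\sum_{j>0}j\dim\mathfrak v(-j)$.

Filter $\mathcal N$ by weight, and filter each $\xi^{-j}B^+/B^+$ by powers of $\xi$. This writes $f$ as a tower of $d$ torsors under line bundles. So $f$ is partially proper and representable in locally spatial diamonds, and
$$Rf_!\Lambda\cong\Lambda[-2d].\tag{4.2}$$
Tate twists are trivial over $\breve E$, and we omit them.

Let $Y_n$ be the fiber of $\mathcal Y$ over $\epsilon_n$, and let $Y_\infty$ be the fiber over $0$. Let $\mathrm{Gr}_G=G(B)/G(B^+)$ be the affine Grassmannian over $\mathrm{Spd}\,\breve E$, and let $x_\lambda=\lambda(\xi)\in\mathrm{Gr}_G$.

Let $\mathrm{Gr}_\mu$ be the Schubert cell containing $\lambda(\xi)^{-1}$, and put $Z_\lambda=\lambda(\xi)\mathrm{Gr}_{\le\mu}$. This is the Schubert variety centered at $x_\lambda$. It is proper and does not depend on $\xi$.

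**Lemma 4.1.** The map $\iota$ identifies $Y_n$ with an open subset of the open cell of $Z_\lambda$.

*Proof.* The map identifies $Y_n$ with $\lambda(\xi)N(B^+)\lambda(\xi)^{-1}/N(B^+)$. This is the translate by $\lambda(\xi)$ of the $N(B^+)$-orbit of $\lambda(\xi)^{-1}$.

Let $P_\lambda$ be the parabolic subgroup with Lie algebra $\mathfrak m_E\oplus\mathfrak v^+$. Then $P_\lambda(B^+)$ fixes $\lambda(\xi)^{-1}$. An element of $G(B^+)$ whose reduction modulo $\xi$ lies in $NP_\lambda$ lies in $N(B^+)P_\lambda(B^+)$. So the orbit is the preimage of the big cell under the map $\mathrm{Gr}_\mu\to G/P_\lambda$ of [FS, Proposition VI.2.4]. In particular it is open. ∎

### 4.2. The torsor

Put
$$\mathcal T=\{(y,g)\in\mathcal Y\times\mathcal G(B_e):g\in\iota(y)\,\mathcal G(B^+)\}.$$
By (4.1), $\underline{\mathcal G_\Sigma}$ acts simply transitively, by right multiplication, on the nonempty fibers of $\mathcal T\to\mathcal Y$.

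**Lemma 4.2.** The image $\mathcal Y^\circ$ of $|\mathcal T|$ in $|\mathcal Y|$ is open and contains $Y_\infty$. The map $\mathcal T\to\mathcal Y^\circ$ is a v-torsor under $\underline{\mathcal G_\Sigma}$.

*Proof.* The group $H$ is an extension of vector groups. So (4.1) gives $H(B)=H(B_e)H(B^+)$ at geometric points, and $Y_\infty\subset\mathcal Y^\circ$.

The group scheme $\mathcal G$ is smooth and affine, with connected fibers, over $F[\epsilon]$. Such a group scheme has a closed embedding in some $\mathrm{GL}_r$ for which $Z=\mathrm{GL}_r/\mathcal G$ is quasi-affine [PZ, Corollary 11.7]. Let $o$ be the base point of $Z$.

Let $T$ be a strictly totally disconnected perfectoid space over $\Delta$. Let $y\in\mathcal N^\lambda(T)$, and let $t\in T$ lie over $\mathcal Y^\circ$. It suffices to find a section of $\mathcal T$ over a neighborhood of $t$.

The modification of $\mathcal O^r$ by $\iota(y)$ is trivial at $t$. By [FS, Theorem III.2.4 and Lemma III.2.6], it is trivial after shrinking $T$. So
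$$\iota(y)=gh,\qquad g\in\mathrm{GL}_r(B_e),\quad h\in\mathrm{GL}_r(B^+).$$
Then $g^{-1}o=ho$ in $Z(B)$. Embed $Z$ as an open subscheme of an affine scheme of finite type. By (4.1), the coordinates of $g^{-1}o$ are continuous functions $|T|\to F$. So $g^{-1}o$ is a continuous map $|T|\to Z(F)$.

At a geometric point over $t$ there is $g_0\in\mathcal G(B_e)\cap\iota(y)\mathcal G(B^+)$. There $g^{-1}g_0\in\mathrm{GL}_r(F)$, and this element maps to $g^{-1}o$. The map $\mathrm{GL}_r\to Z$ is smooth. So after shrinking $T$ we can write $g^{-1}o=\gamma o$, with $\gamma\colon|T|\to\mathrm{GL}_r(F)$ continuous. Now $g\gamma\in\mathcal G(B_e)$ and $\gamma^{-1}h\in\mathcal G(B^+)$, so $g\gamma$ is the required section. ∎

Let $\mathcal L$ and $\mathcal L'$ be the sheaves on $\mathcal Y^\circ$ obtained by twisting $\Pi$ and $\Pi'$ by $\mathcal T$, extended by zero to $\mathcal Y$. They are étale sheaves, since this can be checked v-locally [Sch, §14]. Proposition 3.3 gives a pairing $\mathcal L\otimes\mathcal L'\to\Lambda$.

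Let $\mathrm{BL}\colon\mathrm{Gr}_G\to\mathrm{Bun}_G$ be the Beauville–Laszlo map. Over $Y_n$, the sheaf $\mathcal T$ parametrizes trivializations of the modified $G$-bundle. Hence
$$\mathcal L|_{Y_n}=(\mathrm{BL}^*i_!\pi_n)|_{Y_n}.\tag{4.3}$$

## 5. A Gauss sum

In this section all spaces are over $\mathrm{Spd}\,C$. Put $Y=Y_{\infty,C}$. For a smooth representation $\sigma$ of $H(F)$, let $\mathcal L_\sigma$ be the sheaf on $Y$ obtained by twisting $\sigma$ by $\mathcal T$.

**Proposition 5.1.** The cup product
$$H_c^*(Y,\mathcal L_\eta)\otimes H_c^*(Y,\mathcal L_{\eta^\vee})\to H_c^*(Y,\Lambda)=\Lambda[-2d]$$
is nonzero.

We will use the following fact twice. Let $U$ be a finite-dimensional $F$-vector space, let $Z'\to Z$ be a $\underline U$-torsor, and let $\theta$ be a smooth character of $U$.

$(*)$ The compactly supported cohomology of $Z$ with coefficients in the local system attached to $\theta$ is the space of $U$-coinvariants of $H_c^*(Z',\Lambda)\otimes\theta$.

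Indeed, $U$ is an increasing union of pro-$p$ groups. So taking coinvariants is a sequential colimit of projections to direct summands, and it commutes with $H_c^*$.

*Proof of Proposition 5.1.*

**Step 1: four vector bundles.** In $\mathfrak v\otimes_FB$ consider the lattices
$$\Xi_0=\mathfrak v\otimes_FB^+,\qquad\Xi_\lambda=\bigoplus_j\mathfrak v(j)\otimes_E\xi^jB^+,\qquad\Xi_{\max}=\Xi_0+\Xi_\lambda,\qquad\Xi_{\min}=\Xi_0\cap\Xi_\lambda .$$
The first two are self-dual for $\omega$, so the last two are dual to each other. Glue each lattice to $\mathfrak v\otimes B_e$. This gives vector bundles on the Fargues–Fontaine curve and an exact sequence
$$0\to\mathcal V_{\min}\to\mathcal V_0\oplus\mathcal V_\lambda\to\mathcal V_{\max}\to0 .$$

The bundle $\mathcal V_0$ is trivial. The bundle $\mathcal V_\lambda$ comes from a torsor under $S/Z(G)^\circ$. This torus is anisotropic by Lemma 3.4, so the torsor has Newton point zero. Thus $\mathcal V_\lambda$ is also trivial.

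Next, $H^0(\mathcal V_{\min})=\mathfrak v\cap\mathfrak v^-$, and this is zero. Indeed, the set of $S$-weights occurring in an $F$-rational vector is Galois stable, and by Lemma 3.4 each Galois orbit of weights sums to zero. Since $\mathcal V_{\min}\subset\mathcal V_0$, all slopes of $\mathcal V_{\min}$ are negative. Dually, all slopes of $\mathcal V_{\max}$ are positive.

Let $\widetilde Y$ be the Banach–Colmez space of sections of $\mathcal V_{\max}$, and put
$$R=H^0(\mathcal V_0)\oplus H^0(\mathcal V_\lambda).$$
This is a finite-dimensional $F$-vector space. The sheaf $\underline R$ is the kernel of the map from $\widetilde Y$ to the Banach–Colmez space $\mathcal H^1(\mathcal V_{\min})$, which is separated [FS, Proposition II.3.5]. So $\underline R$ is closed in $\widetilde Y$.

**Step 2: the quadratic sheaf.** Write $v=v^-+v^+$ according to $\mathfrak v_E=\mathfrak v^-\oplus\mathfrak v^+$. The group law of $H$ gives
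$$\mathcal T|_Y=\{(v,c)\in\widetilde Y\times(\mathfrak m\otimes B_e):c\equiv\tfrac12[v^-,v^+]_{\mathfrak m}\bmod B^+\}.$$
This is an $\underline{\mathfrak m}$-torsor over $\widetilde Y$. The map $\tau\colon\widetilde Y\to Y$, $v\mapsto v^-$, is a $\underline{\mathfrak v}$-torsor.

Let $\mathcal K$ be the rank one local system on $\widetilde Y$ attached to the character $\psi_X$ of $\mathfrak m$. Let $\mathcal E_\psi$ be the character sheaf on $B/B^+$ obtained from (4.1) and $\psi$. Then $\mathcal K$ is the pullback of $\mathcal E_\psi$ along
$$\mathsf q(v)=\tfrac12\omega(v^-,v^+).$$
Since $\mathfrak v^\pm$ are Lagrangian,
$$\mathsf q(v+h)-\mathsf q(v)=\mathsf q(h)+\omega(h^-,v)+\tfrac12\omega(v,h).$$
The last term lies in $B_e$, so the pullback of $\mathcal E_\psi$ along it is trivial.

For a geometric point $h$ of $\widetilde Y$, let $\mathcal E_h$ be the pullback of $\mathcal E_\psi$ along $v\mapsto\omega(h^-,v)$. We have shown that, as local systems in the variable $v$,
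$$\mathcal K(v+h)\otimes\mathcal K(v)^{-1}\cong\mathcal E_h(v).\tag{5.1}$$

**Step 3: orthogonality.** We claim that $R\Gamma_c(\widetilde Y,\mathcal E_h)=0$ if $h\notin R$. We work over the geometric point where $h$ is defined.

Glue $(\mathfrak v\oplus F)\otimes B_e$ to the lattice
$$\{(v,t):v\in\Xi_{\max},\ t-\omega(h^-,v)\in B^+\}.$$
This gives an extension
$$0\to\mathcal O\to\mathcal W_h\to\mathcal V_{\max}\to0 .$$
The space $\mathcal H^0(\mathcal W_h)$ of sections is the $\underline F$-torsor over $\widetilde Y$ that defines $\mathcal E_h$.

Suppose the extension splits. A splitting has the form $v\mapsto(v,\omega(u,v))$ with $u\in\mathfrak v\otimes B_e$. It respects the lattices exactly when $u-h^-\in\Xi_{\min}$. Since $h^-\in\Xi_\lambda$ and $h^+\in\Xi_0$, we get $u\in\Xi_\lambda$ and $h-u\in\Xi_0$. So $h=(h-u)+u\in R$.

Thus for $h\notin R$ the extension does not split. Since $\mathrm{Hom}(\mathcal V_{\max},\mathcal O)=0$, this gives $\mathrm{Hom}(\mathcal W_h,\mathcal O)=0$. So all slopes of $\mathcal W_h$ are positive.

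For a bundle with positive slopes, the compactly supported cohomology of the space of sections is one-dimensional [Han, Proposition 4.8]. Translation by $F$ acts on this line through a character. The character is invariant under scaling by $F^\times$, because scaling acts on $\mathcal H^0(\mathcal W_h)$. So it is trivial. As $\psi\ne1$, the claim follows from $(*)$.

**Step 4: the cup product on $\widetilde Y$.** Let $\delta\colon\widetilde Y\times\widetilde Y\to\widetilde Y$ be the difference map, and put $\mathcal F=R\delta_!(\mathcal K\boxtimes\mathcal K^{-1})$. By (5.1) and Step 3, $\mathcal F$ is supported on the closed subspace $\underline R$. The Künneth formula gives
$$R\Gamma_c(\widetilde Y,\mathcal K)\otimes R\Gamma_c(\widetilde Y,\mathcal K^{-1})=R\Gamma_c(R,\mathcal F).$$
The stalk of $\mathcal F$ at $0$ is $R\Gamma_c(\widetilde Y,\Lambda)$. Restriction to this stalk is restriction to the diagonal, which is the cup product.

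On the locally profinite set $R$, the functor $\Gamma_c$ is exact and surjects onto stalks. Hence
$$H_c^*(\widetilde Y,\mathcal K)\otimes H_c^*(\widetilde Y,\mathcal K^{-1})\to H_c^*(\widetilde Y,\Lambda)\quad\text{is surjective.}\tag{5.2}$$

**Step 5: descent to $Y$.** Integration over $\mathfrak v$ gives a map $\tau_!\Lambda\to\Lambda$. By $(*)$ it induces a surjection $H_c^*(\widetilde Y,\Lambda)\to H_c^*(Y,\Lambda)$.

We have $\tau_!\mathcal K^{\pm1}=\mathcal L_{\sigma_\pm}$, where $\sigma_\pm=\text{c-Ind}_{\mathfrak m}^{H(F)}\psi_X^{\pm1}$. By (5.2), the integration pairing $\sigma_+\otimes\sigma_-\to\Lambda$ induces a nonzero cup product on $Y$.

Finally, $\sigma_+$ is a direct sum of copies of $\eta$, and $\sigma_-$ is a direct sum of copies of $\eta^\vee$. On each pair of summands the pairing is a multiple of the canonical one. Since $H_c^*$ commutes with direct sums, the proposition follows. ∎

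## 6. Proof of Theorem 2.2

### 6.1. An automorphism of the family

Since $(X,d\lambda(1))\ne0$, we can choose $t\in E^\times$ such that the element $c_1=\mathrm{tr}_{E/F}(t\,d\lambda(1))\in\mathfrak s$ satisfies
$$\zeta:=\psi_X(c_1)\ne1 .$$
After discarding finitely many $n$, put
$$s_n=\exp(\epsilon_n^2c_1)=N_{E/F}\,\lambda\big(\exp(\epsilon_n^2t)\big)\in S(F).\tag{6.1}$$

By Lemma 3.2, the $s_n$ extend to a continuous section $s$ of $\mathcal G_\Sigma$, whose value at $0$ is the central element $(0,c_1)$. They also extend to a continuous map $\bar s\colon\Sigma\to S(F)$ with $\bar s(0)=1$. We have
$$s\,\iota(y)\,s^{-1}=\iota(\mathrm{Ad}(\bar s)y).$$
Indeed, both sides are polynomial maps in $y$ with coefficients continuous on $\Sigma$, and they agree at each point of $\Sigma$.

So $(y,g)\mapsto(\mathrm{Ad}(\bar s)y,\ sg)$ is an automorphism of the pair $\mathcal T\to\mathcal Y$ over $\Delta$, and it commutes with $\mathcal G_\Sigma$. It induces an automorphism of $Rf_!\mathcal L$, which we also call $s$.

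Over $\epsilon_n$, this automorphism is left translation by $s_n$ on $Y_n\subset\mathrm{Gr}_G$. Over $0$, it is the identity on $Y_\infty$ and multiplication by $\zeta$ on $\mathcal L_\eta$.

### 6.2. Spreading out

**Proposition 6.1.** There are an integer $j$ and an open subgroup $I'\subset I_E$ such that, for all large $n$, some class $\alpha_n\in H_c^j(Y_{n,C},\mathcal L)$ has the following properties:

1. $I'$ fixes $\alpha_n$;
2. $s_n\alpha_n=\zeta\alpha_n$;
3. the image of $\alpha_n$ in $H^j(Y_{n,C},\mathcal L)$ is nonzero.

*Proof.* By (4.2), the cup product is a map of étale sheaves on $\Delta$,
$$R^jf_!\mathcal L\otimes R^{2d-j}f_!\mathcal L'\to\Lambda .$$
By base change and Proposition 5.1, for some $j$ there are germs $\alpha,\alpha'$ at the geometric point $\{0\}\times\mathrm{Spd}\,C$ with $\alpha\cup\alpha'=1$. By §6.1 we have $s\alpha=\zeta\alpha$.

This geometric point is the limit of the spaces $\underline{\Sigma'}\times\mathrm{Spd}\,E'$, where $\Sigma'$ is a neighborhood of $0$ in $\Sigma$ and $E'/\breve E$ is finite. So both germs, and both equations, extend over one such space.

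Take $I'=\mathrm{Gal}(\overline{E'}/E')$. For $\epsilon_n\in\Sigma'$, let $\alpha_n$ and $\alpha_n'$ be the germs at $\{\epsilon_n\}\times\mathrm{Spd}\,C$. Properties 1 and 2 are then clear. Property 3 holds because $\alpha_n\cup\alpha_n'=1$, and the cup product $H_c^*\otimes H_c^*\to H_c^*$ factors through $H^*\otimes H_c^*$. ∎

### 6.3. Passing to a Hecke operator

The point $x_\lambda$ defines a modification $\mathcal E_\lambda$ of the trivial $S$-bundle over $\mathrm{Spd}\,\breve E$. Every component of $\mathrm{Bun}_S$ is isomorphic to $[*/S(F)]$. So $\mathcal E_\lambda$ gives a map $\mathrm{Spd}\,\breve E\to[*/S(F)]$, that is, a homomorphism $\rho\colon I_E\to S(F)$. We have
$$\rho(w)=N_{E/F}\,\lambda\big(\chi_E(w)\big)^{\pm1},\tag{6.2}$$
where $\chi_E\colon I_E\to\mathcal O_E^\times$ is the Lubin–Tate character. The sign depends on conventions and plays no role.

To see (6.2), use the map $N_{E/F}\circ\lambda\colon\mathrm{Res}_{E/F}\mathbb G_m\to S$ to reduce to the line bundle of the untilt divisor on the curve for $E$. Its torsor of isomorphisms with $\mathcal O(1)$ is given by the Lubin–Tate tower [FS, §II.2.1].

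By geometric Satake [FS, Theorem VI.11.1], there is $V\in\mathrm{Rep}_\Lambda({}^LG)$, independent of $n$, whose Satake sheaf over $\breve E$ has as a direct summand the intersection complex for the relative position defining $Z_\lambda$. One can take the induction to ${}^LG$ of the corresponding irreducible representation of $\widehat G$.

Pull back $T_V(i_!\pi_n)$ to $[*/S(F)]\times[*/W_F]$, using the above component of $\mathrm{Bun}_S$ and the map $\mathrm{Bun}_S\to\mathrm{Bun}_G$. Let $\mathsf H_n$ be the total cohomology of this pullback. It is a representation of $S(F)\times W_F$.

Modifications of the $G$-bundle induced by $\mathcal E_\lambda$, along the given divisor, are the same as modifications of the trivial bundle along it. So the fiber of the Hecke stack over the resulting point $\mathrm{Spd}\,\breve E\to\mathrm{Bun}_G\times\mathrm{Div}^1$ is $\mathrm{Gr}_G$. By proper base change, $\mathsf H_n$ has the direct summand
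$$H^*\big(Z_{\lambda,C},\ \mathrm{BL}^*i_!\pi_n\otimes\mathrm{IC}_{Z_\lambda}\big).\tag{6.3}$$

There are two natural actions on (6.3), and they match the action on $\mathsf H_n$ as follows.

- Left translation by $s'\in S(F)$ corresponds to $(s',1)$. This is because $s'$ acts compatibly on the trivial bundle and on $\mathcal E_\lambda$.
- The Galois action of $w\in I_E$ corresponds to $(\rho(w),w)$. This is because the composite $\mathrm{Spd}\,\breve E\to[*/S(F)]\times[*/W_F]$ is given by that homomorphism.

By Lemma 4.1, $Y_n$ is open in $Z_\lambda$, and $\mathrm{IC}_{Z_\lambda}$ restricts to $\Lambda[d]$ on it. By (4.3), the map in Proposition 6.1(3) therefore factors as
$$H_c^j(Y_{n,C},\mathcal L)\to H^{j-d}\big(Z_{\lambda,C},\ \mathrm{BL}^*i_!\pi_n\otimes\mathrm{IC}_{Z_\lambda}\big)\to H^j(Y_{n,C},\mathcal L).$$
Both arrows commute with $I_E$ and with $s_n$. So for large $n$, the image of $\alpha_n$ is a nonzero vector $\beta_n\in\mathsf H_n$ satisfying
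$$(s_n,1)\,\beta_n=\zeta\beta_n,\qquad(\rho(w),w)\,\beta_n=\beta_n\quad(w\in I').\tag{6.4}$$

### 6.4. The contradiction

Let $e'$ be the ramification index of $E/F$, and let $v_E$ be the normalized valuation of $E$. Put
$$u_n=v_E(\epsilon_n^2t)=2ee'm_n+v_E(t).$$
By local class field theory, $\chi_E$ maps $I_E^{u_n}$ onto $1+\mathfrak p_E^{u_n}$. So by (6.1) and (6.2), for large $n$ there is $w_n\in I_E^{u_n}$ with $\rho(w_n)=s_n$.

The group $I'$ is open and independent of $n$, and $u_n\to\infty$. So $w_n\in I'$ for large $n$. Then (6.4) gives
$$(1,w_n)\,\beta_n=\zeta^{-1}\beta_n .$$
By Lemma 2.1, $\zeta^{-1}\ne1$ is an eigenvalue of $\varphi_{\pi_n}(w_n)$ on $V$. In particular $\varphi_{\pi_n}(w_n)\ne1$.

The Herbrand function of $E/F$ takes $u$ to a number at least $u/e'$, so $I_E^{u_n}\subset I_F^{u_n/e'}$. Therefore
$$d(\varphi_{\pi_n})\ \ge\ 2e\,m_n+v_E(t)/e'$$
for all large $n$. This contradicts (2.1). Theorem 2.2 is proved, and with it Theorems A and B and Corollary C. ∎
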